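\documentclass[11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Vol}{Vol}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{question}{Question}
\numberwithin{equation}{section}

\title{Determining an Arbitrary Compact Three-Manifold\\ from the Areas of its Minimal Surfaces}
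\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every smooth compact connected Riemannian 3-manifold with nonempty boundary is determined, up to an isometry fixing the boundary, by the areas of the immersed minimal surfaces that span curves in its boundary. Nothing is assumed about curvature, topology, convexity, foliations or closed minimal surfaces, and the metric need not be known on the boundary. The data include unstable surfaces; least areas alone do not suffice.

The main step is an existence theorem, valid for every metric in dimensions $3$ to $7$: connected minimal hypersurfaces anchored at the boundary pass through every point in every direction. The proofs combine a gluing construction with many catenoidal necks, the Weyl law for the volume spectrum, and the Calder\'on problem on surfaces.
\end{abstract}

\tableofcontents

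\section{Introduction}

Can a compact Riemannian manifold be recovered from the lengths of the geodesics joining its boundary points? Michel \cite{Michel} conjectured that it can when the manifold is simple. Pestov and Uhlmann \cite{PU} proved this for surfaces, and Stefanov, Uhlmann and Vasy \cite{SVU} obtained rigidity in higher dimensions under a convex foliation condition. Some hypothesis is unavoidable, even if non-minimizing geodesics are measured too: sliding a rotationally symmetric bulge along a cylinder changes neither their endpoints nor their lengths (see \cite{CrK}).

Alexakis, Balehowsky and Nachman \cite{ABN} proposed replacing geodesics by minimal surfaces. In the form studied in \cite{CLT,BLST,CLLT2}, where it is called generalized boundary rigidity, the problem is the following.

\begin{question}
Do the areas of the minimal surfaces that span curves in $\partial M$ determine a compact Riemannian 3-manifold $(M,g)$?
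\end{question}

We show that for immersed surfaces the answer is always yes.

The question also arises in the AdS/CFT correspondence, where such areas compute entanglement entropies \cite{RT}. A central difficulty there is that a closed minimal surface, such as a horizon, can act as a barrier for families of surfaces coming from the boundary \cite{EW}. It is then unclear whether areas carry any information about the region behind it.

The paper \cite{ABN} treats balls that are nearly Euclidean, or thin, or minimally foliated from all directions, and conjectures that one foliation by area minimizers suffices. C\^arstea, Lassas, Liimatainen and Tzou \cite{CLLT1} and C\^arstea, Liimatainen and Tzou \cite{CLT} recovered the two fundamental forms of a single minimal surface from the areas of its perturbations. Building on this, \cite{CLLT2} proves the conjecture when the metric is known on an exterior collar. It also proves rigidity of Einstein metrics under a \emph{non-trapping} hypothesis: every point lies on an embedded minimal surface with boundary outside $M$. Busch, Liimatainen, Salo and Tzou \cite{BLST} treat conformal perturbations of analytic metrics under an \emph{ampleness} hypothesis, which prescribes the tangent plane as well. A three-parameter family of curves is used in \cite{ALLS}, under a simplicity assumption, and the linearized problem is studied in \cite{GSUZ}.

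Each of these global results has a hypothesis that makes minimal surfaces reach every point. The general existence theorems of Chodosh and Ketover \cite{ChK} and Mazet and Rosenberg \cite{MR} provide such surfaces in asymptotically flat manifolds that contain no closed minimal surface. We make no assumption of this kind. Our data are as follows.

\begin{defn}
An \textbf{anchored} hypersurface in $(M,g)$ is a minimal immersion $f:\Sigma\to M$ of codimension one, with a choice of unit normal, where $\Sigma$ is compact, connected and orientable, $f^{-1}(\partial M)=\partial\Sigma\neq\emptyset$, and $f$ is transverse to $\partial M$.

Let $\dim M=3$, and let $\gamma$ be a cooriented immersed closed curve in $\partial M$, possibly disconnected. We write $\cA_g(\gamma)\subset\RR$ for the set of areas of the anchored surfaces with boundary $\gamma$.
\end{defn}

Thus $\cA_g(\gamma)$ is only a set of numbers. It does not record the topology of the surfaces, or which areas belong to the same family as $\gamma$ varies.

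\begin{theorem}\label{rigid}
Let $(M_1,g_1)$ and $(M_2,g_2)$ be smooth compact connected Riemannian 3-manifolds whose boundaries are the same nonempty smooth surface $\partial M$. Suppose that $\cA_{g_1}(\gamma)=\cA_{g_2}(\gamma)$ for every $\gamma$.

Then there is a smooth isometry $(M_1,g_1)\to(M_2,g_2)$ which is the identity on $\partial M$.
\end{theorem}

For instance, remove an arbitrarily small ball from any closed Riemannian 3-manifold. The areas of minimal surfaces ending on the small sphere determine the whole of what remains. The geometric input is the next theorem. It says that the non-trapping and ampleness conditions always hold once immersed hypersurfaces are allowed.

\begin{theorem}\label{exist}
Let $(M,g)$ be a smooth compact connected Riemannian manifold of dimension $3\le n\le7$ with nonempty boundary.
\begin{enumerate}
\item[(a)] Let $x\in M$ and let $P\subset T_xM$ be a hyperplane, different from $T_x\partial M$ if $x\in\partial M$. Then some anchored hypersurface is tangent to $P$ at $x$.
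\item[(b)] Let $c:[0,1]\to M$ be a smooth embedded arc which meets $\partial M$ exactly at its endpoints, transversally. Then $c$ is a $C^1$ limit of arcs $f_j\circ c_j$, where $f_j:\Sigma_j\to M$ is anchored and $c_j$ is a path in $\Sigma_j$ with endpoints in $\partial\Sigma_j$.
\end{enumerate}
\end{theorem}

\begin{remark}
Non-minimizing surfaces are necessary. Suppose a ball $M$ contains a round cylinder $S^2\times[0,L]$ separating $\partial M$ from a cap. A least-area surface spanning a simple closed curve has area at most $|\partial M|$. By monotonicity, a minimal surface crossing the cylinder has area at least $cL$. For large $L$, the least areas therefore do not depend on the metric in the cap.

Curves must also be allowed to meet several components of $\partial M$. In the product $S^2\times[0,L]$ the height is harmonic on minimal surfaces, so no anchored surface has its boundary in one end.
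\end{remark}

\begin{remark}
The surfaces we construct have self-intersections, and we do not know whether embedded ones suffice. We prove Theorem \ref{rigid} only in dimension three. In higher dimensions our method would need the anisotropic Calder\'on theorem for indefinite Schr\"odinger operators, whereas the result announced in \cite{OAI} concerns the Laplacian.
\end{remark}

\subsection{Outline of the main ideas.}

Call a point \emph{visible} if it lies on an anchored hypersurface. We first show that the visible region $V$ is as good as the exterior of $M$: a closed connected hypersurface which meets $V$, and fails to be minimal only inside $V$, is entirely visible. To see this, we regard its mean curvature as a force and cancel it with many small catenoidal necks. Each neck leads to its own anchored hypersurface. That hypersurface can be steered from the boundary, so there are no balancing conditions. The analysis of one neck follows the Cauchy data matching of \cite{MPP,FP}, and large arrays of necks go back to the doubling constructions of \cite{KY}.

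This step does not cross a horizon. It does make the invisible set $K$ a barrier. If $d=\dist(\cdot,K)$, then $\Delta_\Sigma\log d\le C$ near $K$ on every minimal hypersurface $\Sigma\subset V$. This is an analogue of Oka's lemma; compare \cite{HL,Gromov}. Hence closed minimal hypersurfaces in $V$ are, on average, nearly tangent to the level sets of $d$ near $K$. We then perturb the metric and use the Weyl law, as in Irie, Marques and Neves \cite{IMN} and Marques, Neves and Song \cite{MNS}, to produce one that is not. Those papers obtain conclusions for generic metrics. Here the perturbation is supported in $V$, where the necks cancel its effect, so the conclusion $K=\emptyset$ holds for the given metric.

For the inverse problem, Baire's theorem pairs a dense set of anchored surfaces in $M_1$ with surfaces in $M_2$. As in \cite{ABN}, the second variation of area gives the Dirichlet-to-Neumann map of the Jacobi operator. We use it to compare normal and tangential velocities, in the spirit of \cite{CLLT2}, and obtain local isometries along each paired surface. Theorem \ref{exist}(b) shows that they fit together.

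\medskip
\textbf{Outline of the paper:} Section \ref{sec:ext} passes to a closed manifold and describes how hypersurfaces are steered. Section \ref{sec:neck} contains the gluing construction. Section \ref{sec:cross} shows that every point is visible. Section \ref{sec:area} extracts local isometries from the area data, and Section \ref{sec:main} proves the two theorems.

\medskip
\textbf{Notation:} We put $k=n-1$. Unless stated otherwise, hypersurfaces are smooth and immersed, with a chosen unit normal $\nu$. The mean curvature $H$ of a Euclidean graph $z=v(x)$ with upward normal is $\Delta v$ to first order. We fix
\[
\beta=\frac1{4k},\qquad \alpha=1-\frac\beta2 .
\]

\section{Extension to a Closed Manifold and Controlled Deformations}\label{sec:ext}

In Sections \ref{sec:ext}--\ref{sec:cross}, $(N,g)$ is a closed connected manifold of dimension $n\ge3$, and $W\subset N$ is a nonempty open set. In the application, $N$ is the double of $M$ with a smooth extension of $g$, and $W=N\setminus M$.

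\begin{defn}
Let $\cS$ be the class of closed connected hypersurfaces $f:\Sigma\to N$ which meet $W$ and satisfy $f(\supp H)\subset W$. Let $V\subset N$ be the union of their images, and let $\cV$ be the set of their tangent hyperplanes.
\end{defn}

We begin with a Runge-type statement. Similar ones are used in \cite{LLS,BLST}.

\begin{lemma}\label{runge}
Let $\Sigma$ be a closed connected Riemannian manifold of dimension at least two, let $J=\Delta+q$ with $q$ smooth and real, and let $U\subset\Sigma$ be open and nonempty.
\begin{enumerate}
\item The $L^2$ projection of $C_c^\infty(U)$ to $\ker J$ is onto.
\item Let $Y\subset\Sigma\setminus\overline U$ be finite. Any 2-jets at the points of $Y$ which satisfy $Ju=0$ there are the jets of a smooth $u$ with $Ju\in C_c^\infty(U)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first claim is unique continuation. For the second, let $T$ be a distribution of order at most two, supported in $Y$, which annihilates all $u$ with $Ju\in C_c^\infty(U)$. It annihilates $\ker J$, so $T=Jv$ for a distribution $v$. Then $v$ annihilates every element of $C_c^\infty(U)$ orthogonal to $\ker J$. After subtracting an element of $\ker J$, we may assume $v=0$ on $U$. By unique continuation on the connected set $\Sigma\setminus Y$, $v$ is supported in $Y$. Since $J$ raises the order of such a distribution by two, $v$ has order zero. So $T$ is a combination of the functionals $u\mapsto Ju(y)$, $y\in Y$, which proves the claim.
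\end{proof}

Let $f:\Sigma\to N$ be a closed connected hypersurface, not necessarily minimal. The graph of a small function $u$ is $y\mapsto\exp_{f(y)}(u(y)\nu(y))$. Let $\cM(u)$ be minus the $L^2(\Sigma)$ gradient of its area. If $\partial_t$ is the unit normal field of Fermi coordinates, then
\begin{equation}\label{Mdef}
\cM(u)\,dA=H_u\,\langle\partial_t,\nu_u\rangle\,dA_u ,
\end{equation}
where the subscript refers to the graph. The linearization of $\cM$ at $0$ has the form $J=\Delta+q$.

Put $C^{-1,\alpha}=(1-\Delta)C^{1,\alpha}(\Sigma)$. This space contains the divergences of $C^{0,\alpha}$ vector fields. Since $\cM$ has divergence form, it is a smooth map $C^{m,\alpha}\to C^{m-2,\alpha}$ near $0$ for all $m\ge1$. By the $W^{2,p}$ estimates, weak-$*$ convergence in $L^\infty$ implies norm convergence in $C^{-1,\alpha}$.

\begin{lemma}\label{steer}
Let $U\subset\Sigma$ be open and nonempty, let $y_0\notin\overline U$, and let $P_0$ be the tangent hyperplane at $y_0$. Let $m\in\{1,2\}$. There is a finite-dimensional space $E\subset C^\infty_c(U)$ with the following property. For $h$ small in $C^{m-2,\alpha}$ and any hyperplane $P$ near $P_0$, there is $(u,e)\in C^{m,\alpha}\times E$ such that
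\begin{equation}\label{control}
\cM(u)=\cM(0)+h+e
\end{equation}
and the graph of $u$ is tangent to $P$ over a point $y_P$ near $y_0$. The solution depends continuously on $(h,P)$, and $\|u\|_{C^{m,\alpha}}\le C(\|h\|+\dist(P,P_0))$.

If the left side of \eqref{control} is computed from the area of a metric $g'$ close to $g$, a solution still exists and depends continuously on $g'$.
\end{lemma}

\begin{proof}
Tangency to $P$ prescribes the 1-jet of $u$ at the foot point $y_P$ of $P$. By Lemma \ref{runge} we can choose $E$ so that $(u,e)\mapsto(Ju-e,u(y_0),du(y_0))$ is onto. Its kernel is finite-dimensional. Restrict to a complement of the kernel and apply the inverse function theorem, with $y_P$ and $g'$ as continuous parameters.
\end{proof}

\begin{corollary}\label{basic}
\begin{enumerate}
\item If $H(y_0)=0$, then an arbitrarily $C^2$-small perturbation of $f$, with the same point and tangent hyperplane at $y_0$, is minimal near $y_0$.
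\item The set $\cV$ is open and contains every hyperplane over $W$. Each element of $\cV$ is tangent to a member of $\cS$ at a point outside $\supp H$.
\end{enumerate}
\end{corollary}

\begin{proof}
For the first claim take $m=2$ and $h=-\chi_sH$, where $\chi_s$ is a cutoff at scale $s$ around $y_0$. Then $\|h\|_{C^{0,\alpha}}=O(s^{1-\alpha})$.

Apply this to a small sphere in $W$ with a prescribed tangent hyperplane at a point where $H=0$. This settles the claims over $W$. Points mapped outside $W$ avoid $\supp H$ by definition. Openness follows from Lemma \ref{steer} with $h=0$ and $\overline U\subset f^{-1}(W)$.
\end{proof}

\section{Cancelling Mean Curvature with Catenoidal Necks}\label{sec:neck}

\subsection{A Single Neck}

A \emph{frame} is an orthonormal basis $F=(e_1,\dots,e_n)$ of a tangent space of $N$. It defines normal coordinates $(x,z)\in\RR^k\times\RR$. Write $r=|x|$ and $B_\rho=\{r\le\rho\}\subset\RR^k$. For a function $v$ on part of $B_{2\rho}$, let $|v|_{m,\alpha}$ be the $C^{m,\alpha}$ norm of $v(\rho\,\cdot)$. A function $\psi$ on $\partial B_\rho$ is \emph{high} if it is $L^2$-orthogonal to the affine functions. Its harmonic extension is denoted by $\cE\psi$.

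Fix $\kappa>0$. For small $\rho$ define $\epsilon$ by $\epsilon^{k-1}=\kappa\rho^k$. The Euclidean catenoid of waist $\epsilon$ is $z=\pm\zeta(r)$, where
\[
\zeta(r)=\int_\epsilon^r\big((t/\epsilon)^{2k-2}-1\big)^{-1/2}dt .
\]
We have $\zeta(r)\le Cr$ and $\zeta(\rho)=o(\rho)$. For $r$ comparable to $\rho$,
\begin{equation}\label{zeta}
\zeta'(r)=\kappa\rho^kr^{1-k}\big(1+O(\rho^2)\big),
\end{equation}
and this expansion may be differentiated.

\begin{lemma}\label{neck}
Let $\rho$ be small, let $F$ be a frame, and let $\psi^\pm$ be high functions with $|\psi^\pm|_{2,\alpha}\le\rho^{2-\beta}$. There is a minimal immersion of $[-1,1]\times S^{k-1}$ into $N$ whose two ends are graphs $z=w^\pm(x)$ over $\{\rho/5\le r\le\rho\}$, such that $w^\pm-\psi^\pm$ is affine on $\partial B_\rho$ and
\[
|w^\pm\mp\zeta-\cE\psi^\pm|_{2,\alpha}=o(\rho^2).
\]
The estimate is uniform in $(F,\psi^+,\psi^-)$, and $w^\pm$ depend continuously on these data.
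\end{lemma}

\begin{proof}
Let $\cC$ be the part of the catenoid where $r\le\rho$, and let $J_0=\Delta_\cC+|A|^2$ be its Euclidean Jacobi operator. Set
\[
\|w\|_m=\sup_{y\in\cC}\ \rho^{-2}(r(y)/\rho)^{-3/2}\,|w|_{m,\alpha;y},
\]
where $|w|_{m,\alpha;y}$ is the scale-invariant H\"older norm on the intrinsic ball of radius $r(y)/10$ about $y$.

\emph{The linear problem.} We construct a right inverse $G$ of $r^2J_0$ such that $Gh$ is affine on each boundary sphere and $\|Gh\|_2\le C\|h\|_0$, with $C$ independent of $\rho$. Rescale so that $\epsilon=1$, and suppose $|h|\le r^{3/2}$. Decompose into spherical harmonics.

In degrees $l=0,1$, solve the ordinary differential equation with zero Cauchy data at the waist. In the variable $\log r$, its coefficients converge exponentially on each end to those of an equation with characteristic roots $l$ and $2-k-l$. Both roots are less than $3/2$, so the solution is $O(r^{3/2})$.

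For the sum $w$ of the remaining modes impose zero boundary values. Let $L=J_0-2k/r^2$ act on rotationally invariant functions, and let $Y$ be the $L^2(S^{k-1})$ norm of $w$ on each cross-section. Where $Y>0$ we have $LY\ge-Cr^{-1/2}$, because $2k$ is the eigenvalue of degree two. For large $r$,
\[
Lr^{3/2}=\big(\tfrac32(k-\tfrac12)-2k+o(1)\big)r^{-1/2}\le-cr^{-1/2}.
\]
Horizontal translations give Jacobi fields of degree one with radial part $r^{1-k}$, so $Lr^{1-k}=-(k+1)r^{-1-k}$. Hence $b=r^{3/2}+C'r^{1-k}$ satisfies $Lb\le-cr^{-1/2}$ everywhere if $C'$ is large. Evaluating at a positive maximum of $Y/b$ gives $Y\le Cb$. The same argument gives uniqueness, and thus existence by the Fredholm alternative. Local elliptic estimates now give the bound on $G$.

\emph{The nonlinear problem.} Orient $\cC$ so that $\nu$ points up on the upper end and down on the lower end. By \eqref{zeta} we can modify $\nu$ by $O(\rho)$, within $\{r\ge\rho/10\}$, to a field $\tilde\nu$ equal to $\pm e_n$ for $r\ge\rho/5$. Write the $g$-mean curvature of $y\mapsto y+w(y)\tilde\nu(y)$ as
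\[
r^2H(w)=r^2J_0w+R(w).
\]
Suppose $\|w\|_2,\|w'\|_2\le C\rho^{-\beta}$. After rescaling by $1/r$ near any point, $\cC$ has bounded geometry, the metric is Euclidean up to $O(r^2)$, and the displacements are $O(\rho^{1-\beta})$. Therefore
\[
\|R(0)\|_0\le C\rho,\qquad \|R(w)-R(w')\|_0\le C\rho^{1-\beta}\|w-w'\|_2 .
\]
Let $w_0$ be $\pm\cE\psi^\pm(x)$ on the two halves of $\cC$, cut off between $r=2\epsilon$ and $r=3\epsilon$. Since $\psi^\pm$ are high, $w_0=O(\rho^{2-\beta}(r/\rho)^2)$ in scale-invariant norms. For $r\ge2\epsilon$, the scaled coefficients of $r^2(J_0-\Delta_x)$ are $O(\epsilon^2/r^2)$. Thus
\[
\|w_0\|_2\le C\rho^{-\beta},\qquad\|r^2J_0w_0\|_0\le C\rho^{-\beta}(\epsilon/\rho)^{1/2}=o(1),
\]
as $\epsilon/\rho=(\kappa\rho)^{1/(k-1)}$. The map $h\mapsto-r^2J_0w_0-R(w_0+Gh)$ is therefore a contraction of the unit ball, and its fixed point has norm $o(1)$. The hypersurface defined by $w=w_0+Gh$ has the stated properties.
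\end{proof}

\subsection{Many Necks}

\begin{prop}\label{glue}
Let $f:S\to N$ be a closed connected hypersurface which meets $W$. Suppose its tangent hyperplanes at the points of $\supp H$ belong to $\cV$. Let $\Gamma\subset S$ be compact and of measure zero, and let $y_0\in\Gamma$.

Then there are arbitrarily $C^1$-small functions $u$ on $S$, with vanishing 1-jet at $y_0$, whose graphs over some neighbourhood of $\Gamma$ are parts of members of $\cS$. In particular, all tangent hyperplanes of $S$ belong to $\cV$.
\end{prop}

\begin{proof}
\emph{Step 1: the positions of the necks.} Choose a small ball $U$ with $\overline U\subset f^{-1}(W)\setminus\Gamma$. Put $H_0=1_{S\setminus U}H$ and $\tau=|S^{k-1}|\kappa\rho^k$. If $\kappa$ is a large multiple of $1+\sup|H|$, we can choose, for each small $\rho$, finitely many points $y_j\in\{H\neq0\}$ with two properties. Their distances from each other and from $\Gamma\cup\overline U$ are at least $5\rho$. With $\sigma_j=\operatorname{sign}H(y_j)$,
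\begin{equation}\label{weak}
\sum_j\sigma_j\tau\,\delta_{y_j}\rightharpoonup H_0\,dA\qquad\text{as }\rho\to0 .
\end{equation}
Indeed, fill most of $\{H\ne0\}\setminus(\Gamma\cup\overline U)$ with small disjoint closed coordinate cubes. In each cube $Q$ select $\lfloor\tau^{-1}\int_Q|H|\rfloor$ points from a grid of spacing $6\rho$. Then refine the cubes slowly as $\rho\to0$.

By Corollary \ref{basic}, each tangent hyperplane of $S$ over $\supp H$ is tangent to some $T\in\cS$ at a point near which $T$ is minimal. Apply Lemma \ref{steer} to $T$ at that point, with $m=1$ and with a control region mapped compactly into $W$. Finitely many of the resulting neighbourhoods of hyperplanes cover the tangent hyperplanes over $\supp H$. For each $j$ take a separate copy $T_j$ of one of these hypersurfaces, whose neighbourhood contains the tangent hyperplane at $y_j$ with a fixed margin.

We take these neighbourhoods, and a number $\delta>0$, so small that near each neck the charts and graphs below distort lengths by less than one percent. Then we take $\rho$ small. Constants $C$ do not depend on $\delta$, $\rho$ or $j$.

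\emph{Step 2: the unknowns.} Let $\chi$ be a fixed cutoff function of $r/\rho$, equal to $0$ for $r\le\rho/4$ and to $1$ for $r\ge\rho/3$. By \eqref{zeta} there is a constant $C_0$ such that
\begin{equation}\label{bump}
b_\rho:=\Delta\big(\chi\cdot(\zeta-\zeta(\rho))\big)\quad\text{satisfies}\quad|b_\rho|\le C_0,\qquad\int_{B_\rho}b_\rho=\tau+o(\rho^k).
\end{equation}
Let $\cK$ be the set of collections $(h_j^+,h_j^-,\ell_j^+,\ell_j^-)_j$ such that:
\begin{itemize}
\item $h_j^+$ is a function on $S$ supported in the ball of radius $\rho/2$ about $y_j$, with $|h_j^+|\le3C_0$ and $|\int h_j^+\,dA-\sigma_j\tau|\le\delta\rho^k$;
\item $h_j^-$ is a function on $\RR^k$ supported in $B_{\rho/2}$, with $|h_j^-|\le3C_0$;
\item $\ell_j^\pm$ are affine functions with $|\ell_j^\pm|\le\rho^{2-\beta}$ on $B_\rho$.
\end{itemize}
With the weak-$*$ topology on the $h_j^\pm$, the set $\cK$ is nonempty, compact, convex and metrizable.

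Fix an element of $\cK$. By \eqref{weak}, every weak-$*$ limit of $\sum h_j^+-H_0$ as $\rho\to0$ is bounded by $C\delta$. So its $C^{-1,\alpha}$ norm is at most $C\delta$ for small $\rho$, uniformly on $\cK$. Lemma \ref{steer} gives $u$ with vanishing 1-jet at $y_0$ and
\begin{equation}\label{mainsheet}
\cM(u)=\sum_jh_j^++1_UH+e,\qquad\|u\|_{C^{1,\alpha}}\le C\delta .
\end{equation}
Let $F_j^+$ be a frame at the point of the graph over $y_j$, with last vector $\sigma_j\nu_u$, chosen continuously in $u$.

For a frame $F$ and an affine function $\ell=a+b\cdot x$, let $F[\ell]$ be the frame at the point $(0,a)$ obtained by Gram--Schmidt from $\partial_{x_1}+b_1\partial_z,\dots,\partial_{x_k}+b_k\partial_z,\partial_z$. Put
\[
F_j=F_j^+[-\zeta(\rho)-\ell_j^+],\qquad F_j^-=F_j[-\zeta(\rho)+\ell_j^-],
\]
and let $P_j$ be spanned by the first $k$ vectors of $F_j^-$. Transplant $h_j^-$ to $T_j$ by centring it at $y_{P_j}$ in a fixed normal chart. Lemma \ref{steer} gives a graph $u_j$ over $T_j$, tangent to $P_j$, with
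\begin{equation}\label{partner}
\cM(u_j)=\cM(0)+h_j^-+e_j .
\end{equation}
The lemma applies because $h_j^-$ is bounded and has small support.

\emph{Step 3: a map from $\cK$ to itself.} We work in the normal coordinates of $F_j$ and omit the index $j$ from the new objects. On balls of radius $O(\rho)$, the changes between the three coordinate systems are rigid motions up to $O(\rho^3)$, with rotation angles $O(\rho^{1-\beta})$. The functions $u,u_j$ are bounded in $C^{1,\alpha}$. So their graphs are given over $B_{2\rho}$ by functions $v^+,v^-$ with
\begin{equation}\label{vpm}
|v^\pm\mp\zeta(\rho)-\ell^\pm|_{1,\alpha}\le C\rho^{1+\alpha}=o(\rho^{2-\beta}).
\end{equation}
Both graphs are minimal over $\{2\rho/3<r<2\rho\}$. By interior estimates, \eqref{vpm} holds in the norm $|\cdot|_{2,\alpha}$ near $\partial B_\rho$.

Let $\psi^\pm$ be the high part of $v^\pm|_{\partial B_\rho}$, and let $w^\pm$ be given by Lemma \ref{neck}. On $\partial B_\rho$ the function $w^\pm-v^\pm$ is affine. Define affine functions $\hat\ell^\pm$ by
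\[
\hat\ell^\pm=\ell^\pm+w^\pm-v^\pm\quad\text{on }\partial B_\rho .
\]
By \eqref{vpm} and Lemma \ref{neck}, $|\hat\ell^\pm|\le C\rho^{1+\alpha}\le\rho^{2-\beta}$ on $B_\rho$.

Next fill in each end of the neck by the graph over $B_\rho$ of
\[
\tilde w^\pm=\chi w^\pm+(1-\chi)\big(\pm\zeta(\rho)+\cE\psi^\pm\big).
\]
This graph is minimal for $r\ge\rho/3$. Its mean curvature is $\Delta\tilde w^\pm+O(\rho)=\pm b_\rho+o(1)$ uniformly, since $\nabla\tilde w^\pm=O(\rho^{1-\beta})$ and $\nabla^2\tilde w^\pm=O(\rho^{-\beta})$. It is also the graph of a function $\tilde u^\pm$ over a domain $D^+\subset S$, respectively $D^-\subset T_j$. Let $\hat h^\pm=\cM(\tilde u^\pm)$, extended by zero, with $\hat h^-$ translated back to the origin.

These functions are bounded by $3C_0$ and supported in the required balls of radius $\rho/2$. For $\tilde u^+$ the factor $\langle\partial_t,\nu\rangle$ in \eqref{Mdef} is $1+O(\delta^2)+o(1)$. Hence \eqref{bump} gives
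\[
\Big|\int\hat h^+dA-\sigma_j\tau\Big|\le\big(C\delta^2+o(1)\big)\rho^k\le\delta\rho^k .
\]
We have defined a map $(h^\pm_j,\ell^\pm_j)\mapsto(\hat h^\pm_j,\hat\ell^\pm_j)$ from $\cK$ to itself. It is continuous by Lemmas \ref{steer} and \ref{neck} and interior regularity near $\partial B_\rho$. By the Schauder--Tychonoff theorem it has a fixed point.

\emph{Step 4: the fixed point.} There $w^\pm=v^\pm$ on $\partial B_\rho$. So $u$ and $\tilde u^+$ agree on $\partial D^+$, and $\cM(u)=\cM(\tilde u^+)$ on $D^+$. Their difference solves a uniformly elliptic linear equation in divergence form, with bounded coefficients, on a domain of diameter $O(\rho)$. By the Poincar\'e inequality it vanishes. Likewise $u_j=\tilde u^-$ on $D^-$.

Thus the two graphs coincide with the two ends of the neck for $\rho/3\le r\le\rho$. For every $j$, delete the graphs over $D^\pm$ and insert the neck. The result is closed and connected. It is two-sided, since each $T_j$ is attached by only one neck. By \eqref{mainsheet} and \eqref{partner}, it is smooth and minimal except on a compact set mapped into $W$. After smoothing near $\overline U$ it belongs to $\cS$. It contains the graph of $u$ near $\Gamma$, and $\delta$ was arbitrarily small.
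\end{proof}

\subsection{The Visible Region}

\begin{prop}\label{hull}
\begin{enumerate}
\item Every hyperplane at a point of $V$ belongs to $\cV$.
\item If a closed connected hypersurface $f:S\to N$ meets $V$ and $f(\supp H)\subset V$, then $f(S)\subset V$.
\end{enumerate}
\end{prop}

\begin{proof}
1. Let $x\in V\setminus W$, and let $\Sigma\in\cS$ pass through $x$. Take normal coordinates at $x$ in which $\Sigma$ is horizontal. For some $\delta>0$, all hyperplanes of slope less than $\delta$ near $x$ lie in $\cV$.

Let $P$ be a non-horizontal hyperplane at $x$. Some Euclidean catenoid with vertical axis is tangent to $P$ at the origin. Take a compact piece $\cC$ of it, so large that its ends have slope much smaller than $\delta$, and extend $\cC$ to a closed hypersurface of $\RR^n$. After dilating the coordinates by $1/\lambda$, the metrics $\lambda^{-2}g$ converge to the Euclidean metric as $\lambda\to0$. Apply the last part of Lemma \ref{steer}, with control region disjoint from $\cC$. We obtain a $g$-minimal hypersurface tangent to $P$ at $x$ which is, after dilation, $C^2$-close to $\cC$.

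Continue each of its ends as a graph of slope less than $\delta$ until it coincides with $\Sigma$, and then follow a separate copy of $\Sigma$. This gives a closed connected hypersurface meeting $W$ whose tangent hyperplanes over $\supp H$ lie in $\cV$. Proposition \ref{glue} shows that $P\in\cV$.

2. Every point of $V$ is joined to $W$ by a path in $V$. Along such a path, attach to $S$ a thin capped tube which reaches $W$ and stays in $V$. By the first part, Proposition \ref{glue} applies to the result.
\end{proof}

\section{Crossing Barriers with the Weyl Law}\label{sec:cross}

\begin{theorem}\label{visible}
If $3\le n\le7$, then $V=N$. Consequently $\cV$ contains every hyperplane.
\end{theorem}

Throughout this section we suppose, for a contradiction, that the compact set $K=N\setminus V$ is nonempty.

\begin{lemma}\label{barrier}
Let $\phi$ be smooth near $x\in K$, with $\phi\le\phi(x)$ on $K$ and $e=\nabla\phi(x)\ne0$. Then $\tr_{e^\perp}\nabla^2\phi(x)\le0$.
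\end{lemma}

\begin{proof}
Suppose not. Normalize so that $\phi(x)=0$ and $|e|=1$, and take normal coordinates $(\xi,z)$ at $x$ with $e=\partial_z$. Let $Q$ be the trace-free part of $\nabla^2\phi(x)|_{e^\perp}$. The graph $z=-\frac12Q(\xi,\xi)$ has zero mean curvature at $x$, and on it $\phi\ge c|\xi|^2$ near $x$. Complete a small piece of it to an embedded sphere contained in $\{\phi>0\}\cup\{x\}$. By Corollary \ref{basic}, we can make the sphere minimal near $x$ while keeping this inclusion. Its mean curvature is then supported in $V$, but it passes through $x\in K$. This contradicts Proposition \ref{hull}.
\end{proof}

\begin{lemma}\label{oka}
There are $d_0,C>0$ with the following property. Let $g'$ be a metric close to $g$ in $C^3$ and equal to $g$ near $K$, and let $d$ be the $g'$-distance to $K$. Let $\Sigma$ be a $g'$-minimal hypersurface. Then on $\{0<d<2d_0\}$, in the sense of distributions and with respect to $g'$,
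\[
\Delta_Nd\le C,\qquad\Delta_\Sigma\log d\le C .
\]
\end{lemma}

\begin{proof}
Take $d_0$ small compared with the injectivity radius. It suffices to prove the inequalities for smooth functions touching from below, since viscosity supersolutions of these linear equations are distributional supersolutions.

Let $\psi\le d$ on $\Sigma$ near $y$, with equality at $y$. Let $x\in K$ be a nearest point to $y$, and let $e$ be the unit tangent of the geodesic from $x$ to $y$. Identify $T_xN$ and $T_yN$ by parallel transport. Since $\psi\le\dist(\cdot,x)$, the gradient $\nabla\psi(y)$ is the tangential part $e^\top$ of $e$. Choose orthonormal bases $\xi_1,\dots,\xi_k$ of $e^\perp$ and $\xi_1',\dots,\xi'_k$ of $T_y\Sigma$ with
\[
\xi_i'=\xi_i\quad(i<k),\qquad\xi_k'=\cos\vartheta\,\xi_k+\sin\vartheta\,e,\qquad0\le\vartheta\le\pi/2 .
\]
Then $\sin\vartheta=|\nabla\psi(y)|$. Define $T$ near $x$ by $T(\exp_x(te+\sum t_i\xi_i))=\exp^\Sigma_y(\sum t_i\xi_i')$, and put
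\[
\phi(x')=\psi(Tx')-\dist(Tx',x').
\]
Then $\phi\le0$ on $K$, $\phi(x)=0$ and $\nabla\phi(x)=e$. Bound the second variation of length using the linear interpolation of the normal components of $\xi_i$ and $\xi_i'$. If $\vec A$ is the vector-valued second fundamental form of $\Sigma$, this gives
\[
\nabla^2\phi(\xi_i,\xi_i)\ge\nabla^2\psi(\xi_i',\xi_i')-\langle e,\vec A(\xi'_i,\xi'_i)\rangle-\delta_{ik}\frac{(1-\cos\vartheta)^2}d-Cd .
\]
Sum over $i$ and use minimality and Lemma \ref{barrier}. Since $(1-\cos\vartheta)^2\le\sin^2\vartheta$, we get $\Delta_\Sigma\psi\le|\nabla\psi|^2/d+Cd$ at $y$. This is $\Delta_\Sigma\log\psi\le C$.

If instead $\psi\le d$ on $N$ near $y$, the same argument with $\xi_i'=\xi_i$ and the exponential map of $N$ gives $\tr_{e^\perp}\nabla^2\psi\le Cd$. Also $\nabla^2\psi(e,e)\le0$, because $\psi\le\dist(\cdot,x)$. Hence $\Delta_N\psi\le C$.
\end{proof}

We now recall three results on the widths $\omega_p(g)$ of a closed manifold of dimension $3\le n\le7$.
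\begin{enumerate}
\item[(W1)] \cite{LMN} As $p\to\infty$, $p^{-1/n}\omega_p(g)\to a_n\Vol(N,g)^{(n-1)/n}$, where $a_n>0$.
\item[(W2)] \cite[Lemmas 1 and 2]{MNS} Each $\omega_p$ is locally Lipschitz in the metric for the $C^0$ norm. Any smooth embedded path of $C^q$ metrics, $q\ge4$, has arbitrarily small smooth perturbations $g_t'$ with the following property. For almost every $t$ and every $p$, there are disjoint closed embedded $g'_t$-minimal hypersurfaces $\Sigma_i$, of total index at most $p$, and positive integers $m_i$, with
\[
\omega_p(g'_t)=\sum m_i|\Sigma_i|,\qquad\frac d{dt}\omega_p(g_t')=\frac12\sum m_i\int_{\Sigma_i}\tr_{\Sigma_i}\partial_tg'_t .
\]
\item[(W3)] \cite{Sharp} Let metrics converge in $C^q$, with $q$ large, to a smooth metric. Closed embedded minimal hypersurfaces for these metrics with bounded area and index subconverge, as varifolds, to a smooth closed embedded minimal hypersurface with multiplicities.
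\end{enumerate}

\begin{lemma}\label{weyl}
Let $\Theta$ be a smooth symmetric 2-tensor with
\[
a:=\frac{n-1}{n\Vol(N)}\int_N\tr\Theta>0,
\]
and put $g_t=g+t\Theta$. For every small $t_0>0$ there are $t\in[0,t_0]$ and a closed connected embedded $g_t$-minimal hypersurface $\Sigma$, possibly one-sided, such that $\int_\Sigma\tr_\Sigma\Theta\ge\frac a2|\Sigma|$ with respect to $g_t$.
\end{lemma}

\begin{proof}
The derivative of $\log\Vol(N,g_t)^{(n-1)/n}$ at $t=0$ is $a/2$. So for small $t_0$, (W1) gives $p$ with $\log\omega_p(g_{t_0})-\log\omega_p(g_0)>at_0/4$. This inequality persists for the perturbed paths in (W2). Each of them therefore has a time at which (W2) applies and
\[
\sum m_i\int_{\Sigma_i}\tr_{\Sigma_i}\partial_tg_t'>\frac a2\sum m_i|\Sigma_i| .
\]
Keep $p$ fixed and let the perturbation tend to zero. The total area is bounded above and below, and $\sum m_i$ is bounded by monotonicity. By (W3) we can pass to the limit, and one component of the limit has the required property.
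\end{proof}

\begin{proof}[Proof of Theorem \ref{visible}]
Let $d$ be the $g$-distance to $K$, and decrease $d_0$ so that $d_0<\max d$. For small $s$ put $\Omega_s=\{s<d<2s\}$. Constants below do not depend on $s$.

Let $\chi$ be the piecewise linear function which rises from $0$ to $1$ on $[s,2s]$, falls back to $0$ on $[d_0/2,d_0]$, and is constant elsewhere. Testing $\Delta d\le C$ with $e^{-Cd}\chi(d)$ gives $\int e^{-Cd}\chi'(d)\ge0$. Hence
\begin{equation}\label{shell}
\Vol(\Omega_s)\ge cs .
\end{equation}

We next construct a smooth substitute for $\nabla d\otimes\nabla d$. Call the unit tangent at $y$ of a shortest geodesic from $K$ to $y$ a \emph{minimizing direction}. Limits of minimizing directions are minimizing, and the direction is unique where $d$ is differentiable. Choose a compact set of such points in $\Omega_s$ with at least half the volume of $\Omega_s$. Cover it by finitely many balls with closures in $\Omega_s$, such that on each closed ball all minimizing directions are within $1/20$ of a smooth unit field $X_i$. Take smooth $\chi_i\ge0$ supported in these balls, with $\sum\chi_i\le1$ and equality on the compact set. Put
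\[
\Theta=\sum_i\chi_i\Big(X_i^\flat\otimes X_i^\flat-\frac1{2n}g\Big).
\]
Then $\int\tr\Theta\ge\frac14\Vol(\Omega_s)$.

Let $d_t$ be the distance to $K$ for $g_t=g+t\Theta$. Take $t_0$ so small that for $0\le t\le t_0$ Lemma \ref{oka} applies, $s/2<d_t<4s$ on $\Omega_s$, and the $g_t$-minimizing directions on the $i$-th ball are within $1/10$ of $X_i$. Since $(n-1)/(2n)\ge1/3$, after decreasing $t_0$ we also have
\begin{equation}\label{minor}
\tr_P\Theta\le|e^P|^2
\end{equation}
with respect to $g_t$. Here $P$ is any hyperplane at a point of $\Omega_s$, $e$ is any minimizing direction there, and $e^P$ is its projection to $P$.

Lemma \ref{weyl} and \eqref{shell} give $t\le t_0$ and a closed connected $g_t$-minimal $\Sigma$ with
\begin{equation}\label{lower}
\int_\Sigma\tr_\Sigma\Theta\ge cs\,|\Sigma| .
\end{equation}
If $\Sigma$ is one-sided, replace it by its two-sided cover. It meets $\supp\Theta\subset V$, and its $g$-mean curvature is supported there. By Proposition \ref{hull}, it lies in $V$.

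Thus $d_t>0$ on $\Sigma$. We may test $\Delta_\Sigma\log d_t\le C$ with the Lipschitz function $\min\{\log8,\log^+(4s/d_t)\}$, which gives
\[
\int_{\Sigma\cap\{s/2<d_t<4s\}}|\nabla^\Sigma\log d_t|^2\le C|\Sigma| .
\]
Almost everywhere on $\Sigma$, the gradient $\nabla^\Sigma d_t$ is the tangential part of a minimizing direction. So \eqref{minor} yields
\[
\int_\Sigma\tr_\Sigma\Theta\le\int_{\Sigma\cap\Omega_s}|\nabla^\Sigma d_t|^2\le Cs^2|\Sigma| .
\]
For small $s$ this contradicts \eqref{lower}. Hence $V=N$, and the last claim follows from Proposition \ref{hull}.
\end{proof}

\section{From Area Data to Local Isometries}\label{sec:area}

In this section $n=3$.

\subsection{Variations of Anchored Surfaces}

Let $f:\Sigma\to M$ be anchored. Extend it to an immersion of $\Sigma\times(-z_0,z_0)$ under which the preimage of $\partial M$ is $\partial\Sigma\times(-z_0,z_0)$, with $\partial_z$ on the side of $\nu$. The extension along $\partial M$ can be prescribed in advance. Nearby anchored surfaces are graphs $z=u(y)$. The boundary curve $\gamma_\varphi$ of such a graph depends only on $\varphi=u|_{\partial\Sigma}$.

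The Jacobi operator $C^{2,\alpha}(\Sigma)\to C^{0,\alpha}(\Sigma)$, without boundary conditions, is onto by unique continuation, and its Dirichlet problem is Fredholm of index zero. So the small minimal graphs form a Banach manifold $\cZ\subset C^{2,\alpha}(\Sigma)$, and
\[
\pi:\cZ\to C^{2,\alpha}(\partial\Sigma),\qquad\pi(u)=u|_{\partial\Sigma},
\]
is a smooth Fredholm map of index zero (compare \cite{White}). We call $u$ \emph{nondegenerate} if $d\pi_u$ is invertible. Equivalently, no nonzero Jacobi field vanishes on $\partial\Sigma$.

After shrinking $\cZ$, the map $\pi$ is proper on its closure, and some finite-dimensional space $E\subset C^\infty(\partial\Sigma)$ is transverse to $\pi$. For smooth $\varphi$, the set $\pi^{-1}(\varphi+E)$ is a finite-dimensional manifold of smooth surfaces. It follows that smooth surfaces are dense in $\cZ$. Sard's theorem on these manifolds shows, as in \cite{Smale}, that the critical values of $\pi$ meet $C^\infty(\partial\Sigma)$ in a nowhere dense set.

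For $u\in\cZ$, let $\eta$ be the outward conormal and $ds$ the boundary length element. Define $m>0$ and the contact angle $\theta\in(0,\pi)$ by
\[
\langle\partial_z,\eta\rangle=m\cos\theta,\qquad\langle\partial_z,\nu\rangle=m\sin\theta .
\]
Thus $m$ is the length of the component of $\partial_z$ normal to $\gamma_\varphi$. Both $m$ and $ds$ depend only on $\varphi$ and the metric of $\partial M$. The first variation of the area $\mathbf A$ on $\cZ$ is
\begin{equation}\label{first}
d\mathbf A_u(\dot u)=\int_{\partial\Sigma}\dot\varphi\,\mathbf p(u),\qquad\mathbf p(u)=m\cos\theta\,ds .
\end{equation}

Now let $u$ be smooth. Write the velocity of a variation in $\cZ$ as $\psi\nu+X$, with $X$ tangent. Then $\psi$ is a Jacobi field with boundary value $m\sin\theta\,\dot\varphi$. If $B=\nabla\nu$ is the shape operator, then
\begin{equation}\label{nudot}
\dot\nu=-\nabla\psi+BX .
\end{equation}
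Differentiating $\mathbf p=\langle\partial_z,\eta\rangle ds$ therefore gives $\dot{\mathbf p}=(m\sin\theta\,\partial_\eta\psi+a_0\dot\varphi+a_1\partial_s\dot\varphi)\,ds$, with smooth coefficients independent of the variation. After integrating by parts, there is a smooth function $a$ such that
\begin{equation}\label{second}
\int_{\partial\Sigma}\dot\varphi\,\dot{\mathbf p}=\int_{\partial\Sigma}\psi\,\partial_\eta\psi\,ds+\int_{\partial\Sigma}a\,\dot\varphi^2\,ds .
\end{equation}
Moreover,
\begin{equation}\label{symbol}
\int_{\partial\Sigma}\psi\,\partial_\eta\psi\,ds=\int_{\partial\Sigma}\psi\,|\partial_s|\psi\,ds+O\big(\|\psi\|^2_{H^{-1/2}(\partial\Sigma)}\big).
\end{equation}
Indeed, the left side is $\int_\Sigma|\nabla\psi|^2-q\psi^2$, where $\Delta+q$ is the Jacobi operator. It is unchanged if we add a Jacobi field vanishing on $\partial\Sigma$. So we may assume that $\psi$ differs from the harmonic function $\psi_0$ with the same boundary values by $O(\|\psi_0\|_{L^2})=O(\|\psi\|_{H^{-1/2}(\partial\Sigma)})$ in $H^1_0$. Finally, on a surface the Dirichlet-to-Neumann map of $\Delta$ is $|\partial_s|$ modulo a smoothing operator.

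We shall test these formulas with $\dot\varphi_j=\chi\cos(jt)$, where $t$ is a parameter on an arc of $\partial\Sigma$ and $\chi$ is smooth and supported in the arc. They give
\begin{equation}\label{limit}
\lim_{j\to\infty}\frac1j\int_{\partial\Sigma}\dot\varphi_j\,\dot{\mathbf p}_j=\frac12\int\chi^2m^2\sin^2\theta\,dt .
\end{equation}
The limit is unchanged if $\dot\varphi_j$ is modified by a term tending to zero in $C^\infty$.

\begin{lemma}\label{nondeg}
Smooth nondegenerate surfaces are dense in $\cZ$.
\end{lemma}

\begin{proof}
Otherwise $d\pi$ has constant corank $l\ge1$ on some open set. By the rank theorem, $\pi$ is locally a submersion onto a submanifold $Z=\{G=0\}$, where $G$ is a submersion to $\RR^l$. By \eqref{first}, $\mathbf A$ is constant on the fibres, so $\mathbf A=\mathbf A_0\circ\pi$ with $\mathbf A_0$ smooth near $Z$. Hence, as functionals of $\dot\varphi$,
\begin{equation}\label{multiplier}
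\mathbf p(u)=d\mathbf A_0(\pi(u))+\lambda(u)\cdot dG(\pi(u))
\end{equation}
for a smooth $\RR^l$-valued function $\lambda$.

If $\dot\varphi=0$ and $\dot\lambda=0$, then $\dot{\mathbf p}=0$. So $\psi$ has zero Cauchy data and vanishes. Thus $\lambda$ is a coordinate system on each fibre. Fix a fibre over a smooth $\varphi$. By \eqref{multiplier}, $\cos\theta(y)$ is an affine function of $\lambda$ for each $y\in\partial\Sigma$, and it is nonconstant for some $y$.

At each point of the fibre, lift $\dot\varphi\in T_\varphi Z$ to the variation with $\dot\lambda=0$. Then
\[
\int\dot\varphi\,\dot{\mathbf p}=(d^2\mathbf A_0+\lambda\cdot d^2G)(\dot\varphi,\dot\varphi)
\]
is affine in $\lambda$. By the Fredholm alternative, $T_\varphi Z$ is the annihilator of finitely many smooth functions. So it contains the functions $\dot\varphi_j$ after corrections tending to zero in $C^\infty$. Now \eqref{limit} shows that $\sin^2\theta(y)$ is affine in $\lambda$ for every $y$. This is impossible when $\cos\theta(y)$ is affine and nonconstant.
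\end{proof}

\subsection{Matching Surfaces in the Two Manifolds}

From now on $M_1$ and $M_2$ are as in Theorem \ref{rigid}. Near a nondegenerate surface, the area is a smooth function of $\varphi$. Call an anchored surface of $M_1$ \emph{matched} if it is nondegenerate and there is a nondegenerate anchored surface of $M_2$ with the same boundary, such that the two area functions agree for all $\varphi$ in a neighbourhood of $0$ in $C^\infty$.

\begin{lemma}\label{match}
Every anchored surface of $M_1$ is a $C^2$ limit of matched ones.
\end{lemma}

\begin{proof}
By Lemma \ref{nondeg} we may assume the surface is nondegenerate. Let $\mathbf A_1$ be its area function on an arbitrarily small open neighbourhood $\cO$ of $0$ in $C^\infty(\partial\Sigma)$.

Consider all anchored surfaces of $M_2$ with boundary $\gamma_\varphi$, $\varphi\in\cO$. They have countably many topological types, and those of each type form a separable metric space. So countably many manifolds $\cZ$ as above cover them, each built from the same family $\gamma_\varphi$ of boundary curves. The critical values of the corresponding maps $\pi$ form a meagre subset of $\cO$. The regular points are covered by countably many open sets on which $\pi$ is a diffeomorphism. These give continuous area functions $\mathbf A_{2,i}$ on open sets $\cO_i\subset\cO$.

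By hypothesis, $\mathbf A_1(\varphi)\in\cA_{g_2}(\gamma_\varphi)$ for every $\varphi\in\cO$. Hence the sets $\{\varphi\in\cO_i:\mathbf A_1(\varphi)=\mathbf A_{2,i}(\varphi)\}$ cover $\cO$ up to a meagre set. Each is closed in $\cO_i$. By Baire's theorem one of them has an interior point.
\end{proof}

We use the following solution of the Calder\'on problem on surfaces.

\begin{theorem}[{\cite[Theorem 1.1]{CLT}}]\label{calderon}
Let $(\Sigma_i,h_i)$, $i=1,2$, be smooth compact connected orientable surfaces with the same boundary, and let $q_i\in C^\infty(\Sigma_i)$. Suppose the operators $\Delta_{h_i}+q_i$ have no Dirichlet kernel and have the same Dirichlet-to-Neumann map. Then there are a diffeomorphism $F:\Sigma_1\to\Sigma_2$ and a smooth function $\lambda>0$ with $h_1=\lambda F^*h_2$ and $q_1=\lambda^{-1}F^*q_2$. On the boundary, $F$ is the identity and $\lambda=1$.
\end{theorem}

A family of germs of maps is called \emph{continuous} if it is locally represented by a single map. Local isometries are understood to take boundary points to boundary points.

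\begin{prop}\label{local}
Suppose $g_1$ and $g_2$ induce the same metric on $\partial M$, and let $f:\Sigma\to M_1$ be matched. Then there is a continuous family $\Phi_y$, $y\in\Sigma$, of germs at $f(y)$ of local isometries from $M_1$ to $M_2$. For $y\in\partial\Sigma$, the germ $\Phi_y$ is the identity on $\partial M$.
\end{prop}

\begin{proof}
\emph{Step 1: identifying the surfaces.} Let $f_i^\varphi:\Sigma_i\to M_i$ be the two families, with $\Sigma_1=\Sigma$. For each small $\varphi$, \eqref{first} gives $\theta_1=\theta_2$. So the Jacobi fields produced by any $\dot\varphi$ have the same boundary values. Subtract the two identities \eqref{second}, use \eqref{symbol}, and insert $\dot\varphi_j$. As $j\to\infty$ the error term tends to zero, so the two functions $a$ agree. By \eqref{second} and polarization, the Jacobi operators have the same Dirichlet-to-Neumann map.

Theorem \ref{calderon} gives a conformal diffeomorphism $F_\varphi:\Sigma_1\to\Sigma_2$ which identifies Jacobi fields with equal boundary values. Apply Lemma \ref{runge} to a closed extension of $\Sigma_2$. It shows that Jacobi fields separate points, and realize every 2-jet allowed by the equation, including at boundary points. So finitely many of them embed $\Sigma_2$ in a Euclidean space. The Jacobi fields with the same boundary values still do so for nearby $\varphi$, and $F_\varphi$ intertwines the embeddings of $\Sigma_1$ and $\Sigma_2$. Hence $F_\varphi$ is smooth in $\varphi$ along finite-dimensional families.

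Replace $f_2^\varphi$ by $f_2^\varphi\circ F_\varphi$. Both families are now defined on $\Sigma$ and agree on $\partial\Sigma$. Their induced metrics $h_1,h_2$ are conformal, and their Jacobi fields coincide. The velocities in a direction $\dot\varphi$ are
\[
\psi\nu_i+df_i(X_i^\psi),\qquad i=1,2,
\]
with the same Jacobi field $\psi$, and every smooth Jacobi field occurs. Put $Y^\psi=X_1^\psi-X_2^\psi$. It vanishes on $\partial\Sigma$, because there the velocities, the angles and the metrics $h_i$ agree.

\emph{Step 2: the tangential velocities agree.} Consider a two-parameter family, with normal velocities $\psi,\psi'$ in the parameters $t,t'$. By \eqref{nudot} and the symmetry of $B_i$,
\[
\partial_t\psi'-\partial_{t'}\psi=d\psi'(X_i^\psi)-d\psi(X_i^{\psi'}).
\]
The left side does not depend on $i$, so $d\psi'(Y^\psi)=d\psi(Y^{\psi'})$. Near any point we can choose two fields $\psi'$ with independent differentials. It follows that $Y^\psi$ is a pointwise linear function of $d\psi$, with smooth coefficients which vanish on $\partial\Sigma$.

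The induced metrics vary by $h_i^{-1}\dot h_i=2\psi B_i+h_i^{-1}\mathcal L_{X_i^\psi}h_i$. Since they remain conformal, the trace-free parts agree for $i=1,2$. In a complex coordinate $w$, identify $Y^\psi$ with its $\partial_w$ component. The two facts then read
\[
Y^\psi=b_1\psi_w+b_2\psi_{\bar w},\qquad\partial_{\bar w}Y^\psi=\mu\psi,
\]
where $\mu$ represents $B_2-B_1$. By the Jacobi equation, $\psi_{w\bar w}$ is a multiple of $\psi$. So at any point where $\psi=0$,
\[
(\partial_{\bar w}b_1)\psi_w+(\partial_{\bar w}b_2)\psi_{\bar w}+b_2\psi_{\bar w\bar w}=0 .
\]
We can prescribe $\psi$, $\psi_w$ and $\psi_{\bar w\bar w}$ independently at any point. Hence $b_2\equiv0$, and then $\partial_{\bar w}b_1\equiv0$. Thus $b_1\partial_w\otimes\partial_w$ is a holomorphic tensor on $\Sigma$ which vanishes on $\partial\Sigma$, so it is zero. We conclude that $X_1^\psi=X_2^\psi=:X^\psi$ and $B_1=B_2=:B$, for every small $\varphi$.

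\emph{Step 3: the metrics agree.} The shape operators vary by
\[
\dot B=-h_i^{-1}\nabla_{h_i}^2\psi-\psi(B^2+R_i)+\mathcal L_{X^\psi}B ,
\]
where $R_i$ is an ambient curvature term. At a given point choose $\psi$ with vanishing 1-jet and nonzero Hessian $Q$. Then $h_1^{-1}Q=h_2^{-1}Q$ there. Since $h_1$ and $h_2$ are conformal, they are equal.

Finally, choose a finite-dimensional space $E$ of directions $\dot\varphi$ whose Jacobi fields have no common zero on $\Sigma$. The maps $\mathbf f_i(y,\varphi)=f_i^\varphi(y)$ are submersions near $\Sigma\times\{0\}$ in $\Sigma\times E$, and restrict to the same submersion from $\partial\Sigma\times E$ to $\partial M$. Both satisfy
\[
|d\mathbf f_i(v,\dot\varphi)|^2=\psi^2+|v+X^\psi|_{h_1}^2 .
\]
Hence $\mathbf f_1^*g_1=\mathbf f_2^*g_2$, and the two maps have the same local fibres. Near each $(y,0)$ we can therefore write $\mathbf f_2=\Phi_y\circ\mathbf f_1$ for a unique germ $\Phi_y$. These germs have the stated properties.
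\end{proof}

\section{Proof of the Main Theorems}\label{sec:main}

\subsection{Proof of Theorem \ref{exist}}

Extend $g$ to the double $N$ of $M$, and put $W=N\setminus M$. Let $f:\Sigma\to N$ belong to $\cS$, and let $y_0\in f^{-1}(M)$ be a point where $f$ is not tangent to $\partial M$. We first perturb $f$ within $\cS$, keeping its point and tangent hyperplane at $y_0$, so that it becomes transverse to $\partial M$.

Choose $U$ with $\overline U\subset f^{-1}(W)$. The set of points where $f$ is tangent to $\partial M$ is compact. By Lemma \ref{runge}, there are finitely many functions $\psi_i$ with no common zero on this set, with vanishing 1-jet at $y_0$, and with $J\psi_i\in C_c^\infty(U)$. Enlarge the space $E$ of Lemma \ref{steer} to contain the $J\psi_i$. The small solutions of \eqref{control} with $h=0$ and $P=P_0$ then form a finite-dimensional smooth family in $\cS$, and the $\psi_i$ are among its velocities. By parametric transversality, almost every member near $f$ is transverse to $\partial M$.

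For such a member, $f^{-1}(M)$ is a compact manifold with boundary on which $f$ is minimal. Each component has nonempty boundary, because $\Sigma$ is connected and meets $W$. So each component is anchored, after passing to its orientation cover if necessary.

Part (a) now follows from Theorem \ref{visible}.

For (b), extend $c$ slightly beyond both endpoints to an embedded arc $\Gamma\subset N$. It lies on an embedded sphere $S$, the boundary of a thin tube running beside it, and $S$ meets $W$. By Theorem \ref{visible}, Proposition \ref{glue} applies to $S$ and $\Gamma$. It gives members of $\cS$ containing arcs that converge to $\Gamma$ in $C^1$. We make these members transverse to $\partial M$ as above. The arcs eventually cross $\partial M$ exactly twice, near the endpoints of $c$. The part between the crossings lies in one component of the preimage of $M$, which proves (b).\qed

\subsection{Proof of Theorem \ref{rigid}}

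\subsubsection{The metric on the boundary:}

Consider a matched surface. The first and second derivatives of the two area functions agree, so \eqref{first} and \eqref{limit} give
\[
m_1\cos\theta_1\,ds_1=m_2\cos\theta_2\,ds_2,\qquad m_1\sin\theta_1=m_2\sin\theta_2 .
\]
Let $L\subset T_x\partial M$ be a tangent line of the boundary curve. The quantity $a(x)=m_1ds_1/(m_2ds_2)$ is the ratio of the two area elements of $\partial M$. The quantity $b(L)=m_1/m_2$ is the ratio of the two norms on $T_x\partial M/L$. Both are continuous and independent of the surface, and
\[
a(x)^2\cos^2\theta_1+b(L)^2\sin^2\theta_1=1 .
\]
By Theorem \ref{exist}(a) and Lemma \ref{match}, this holds for every $L$ and every value of $\sin^2\theta_1$ in $(0,1]$. Hence $a=b=1$, and $ds_1=ds_2$ on every line. The two metrics on $\partial M$ agree, so Proposition \ref{local} applies.

\subsubsection{Construction of the isometry:}

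Let $c:[0,1]\to M_1$ be a path with $c(0)\in\partial M$. A \emph{continuation} along $c$ is a continuous family $\Phi_t$ of germs at $c(t)$ of local isometries to $M_2$, such that $\Phi_0$ is the identity on $\partial M$. There is at most one, since a local isometry is determined by its 1-jet at a point. If it exists, it is represented by finitely many maps. The same maps then give the continuation along every uniformly close path starting on $\partial M$.

Let $R\subset M_1\times M_2$ be the set of pairs $(c(1),\Phi_1(c(1)))$ obtained from continuations. The inverse germs form a continuation along the image path. So exchanging $M_1$ and $M_2$ in this definition gives the same relation.

By Proposition \ref{local}, every point of a matched surface is the first entry of a pair in $R$, and its boundary points $x$ give pairs $(x,x)$. By Theorem \ref{exist}(a) and Lemma \ref{match}, $R$ projects to a dense subset of $M_1$, and $(x,x)\in\overline R$ for all $x\in\partial M$. By symmetry, $R$ also projects to a dense subset of $M_2$.

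We claim that
\begin{equation}\label{lip}
\dist_{g_2}(\hat x,\hat x')\le\dist_{g_1}(x,x')\qquad\text{for all }(x,\hat x),(x',\hat x')\in R .
\end{equation}
Let $c$ and $c'$ be paths defining the two pairs, and let $\sigma$ be a smooth path from $x$ to $x'$. Run through $c$, $\sigma$ and the reverse of $c'$ on the three thirds of $[0,1]$. By general position, the resulting path is a uniform limit of arcs as in Theorem \ref{exist}(b), in such a way that the length of the middle third tends to the length of $\sigma$. By that theorem and Lemma \ref{match}, we may take the approximating paths on matched surfaces, with endpoints on their boundaries.

The germs of Proposition \ref{local} give a continuation along the first third of such a path, and along the reverse of the last third. They therefore carry the middle third to a path in $M_2$ of the same length, whose endpoints tend to $\hat x$ and $\hat x'$. Hence $\dist_{g_2}(\hat x,\hat x')$ is at most the length of $\sigma$, which proves \eqref{lip}.

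By symmetry, equality holds in \eqref{lip}. So $\overline R$ is the graph of a distance-preserving bijection $\Phi:M_1\to M_2$ which fixes $\partial M$ pointwise. By the Myers--Steenrod theorem, $\Phi$ is a smooth isometry between the interiors. It preserves the distance to $\partial M$ and the nearest boundary point, so it is the identity in boundary normal coordinates. Thus $\Phi$ is smooth up to the boundary.\qed

\end{document}
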